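\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\f}{\varphi}
\newcommand{\tf}{\widetilde{\varphi}}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Two weight Hilbert transform and a criterion for the noncommutative Perron--Frobenius--Ruelle theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

Let $T$ be a hyperbolic polynomial of degree $d$ with real Julia set. If a point mass $\delta_y$ is pulled back $m$ times by a Ruelle operator of $T$, the result is a measure with $d^m$ atoms. This measure has a Jacobi matrix $J_m(y)$ of size $d^m$. By the classical Perron--Frobenius--Ruelle theorem, every fixed corner of $J_m(y)$ forgets $y$ exponentially fast. Volberg and Yuditskii \cite{VY} asked whether the \emph{whole} matrix forgets $y$ in the operator norm. They called such a statement a noncommutative Perron--Frobenius--Ruelle theorem. Their aim was the limit periodicity of Jacobi matrices with singular continuous spectrum.

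We find exactly when the Ruelle operator of a real analytic potential $\f$ contracts Jacobi matrices exponentially, for every such $T$. This happens if and only if a certain two weight estimate for the Hilbert transform holds, and this in turn happens if and only if
\begin{equation}\label{crit}
P(\f)+P(-\f-2\log|T'|)<0\,,
\end{equation}
where $P$ is the topological pressure. The same inequality is necessary and sufficient for the Jacobi matrix of the Gibbs measure of $\f$ to be limit periodic at an exponential rate, in the sense made precise in Theorem \ref{Main}. It holds for all the geometric potentials $-t\log|T'|$, $0\le t\le2$. In particular, \emph{the Hausdorff measure on the Julia set always has a limit periodic Jacobi matrix}. On the other hand, for every $T$ it fails for some Bernoulli measures. So the noncommutative theory has a threshold which the classical theory does not have.

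This circle of questions is one of the two motivations that Nazarov, Treil and Volberg give in \cite{NTV} for their work on the two weight Hilbert transform. The two weight problem itself has since been solved in \cite{LSSU}, \cite{L}, \cite{H}, but the spectral question does not follow from that solution. The two weight estimate was used in \cite{VY}, \cite{PVY1} to show that $J_m(y)$ is Lipschitz in $y$ uniformly in $m$, whereas one needs the Lipschitz constant to tend to zero. This was achieved in \cite{VY}, \cite{PVY2} for \emph{sufficiently} hyperbolic polynomials, where a small parameter is available. Our main point is that no small parameter is needed: boundedness improves itself to exponential decay.

Let us describe the difficulty. The Jacobi coefficients with index near $n$ are governed by a $2\times2$ matrix measure, built from two consecutive orthonormal polynomials. Under $T$ this measure is transformed by a matrix Ruelle operator. The weights of that operator depend on all the $d$-adic digits of $n$, and for a general potential we have no formula for them. (For the quadratic family such operators were studied in \cite{ELY} with the help of special rational weights.) Positivity, which drives the scalar theory, is not enough here, because a matrix Ruelle operator can split into two scalar ones that never communicate. The whole problem is to exclude this splitting.

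We do it as follows. The two weight estimate shows that orthogonal polynomials, seen at any small scale, have uniformly analytic coordinates. If there is no exponential mixing, compactness then produces two positive measures on the Julia set whose Cauchy transforms, corrected by analytic functions, have an analytic product. Such a product has finitely many zeros. But $T$ folds the line at each critical point, and we show that every preimage of a fold forces a zero.

Apart from the classical thermodynamic formalism and basic facts on orthogonal polynomials, the proof is self-contained.

\section{Ruelle operators, Jacobi matrices and two weights. Preliminaries}

Put $I=[-1,1]$. We call a real polynomial $T$ of degree $d\ge2$ \emph{expanding} if there are disjoint closed intervals $I_1<\dots<I_d$ in $(-1,1)$, each of which is mapped by $T$ onto $I$. Every hyperbolic polynomial with real Julia set takes this form after an affine change of variable. The Julia set $E=\bigcap_mT^{-m}(I)$ is a Cantor set of zero length. Here and below $T^m$ is the $m$-th iterate.

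A \emph{potential} is a real valued, real analytic function $\f$ on $I_1\cup\dots\cup I_d$. Its Ruelle operator acts on $C(I)$ by
$$
\cL_\f f(y)=\sum_{T(x)=y}e^{\f(x)}f(x)\,.
$$
The Perron--Frobenius--Ruelle theorem (see \cite{PU}) provides a number $P(\f)$, a real analytic function $\rho_\f>0$ on $I$, and a probability measure $\mu_\f$ with support $E$, such that
\begin{equation}\label{PFR}
e^{-mP(\f)}\cL_\f^mf\to\rho_\f\int f\,d\mu_\f\quad\text{uniformly on } I,\qquad f\in C(I)\,.
\end{equation}
We have $\cL_\f\rho_\f=e^{P(\f)}\rho_\f$ and $\cL_\f^*\mu_\f=e^{P(\f)}\mu_\f$, and the pressure $P$ is convex. We call $\mu_\f$ the Gibbs measure of $\f$.

For a finite positive measure $\nu$ on $I$, let $p_n=p_n^\nu$ be the orthonormal polynomials with positive leading coefficients. They satisfy
$$
xp_n=a_{n+1}p_{n+1}+b_np_n+a_np_{n-1},\qquad a_0=0,\quad p_{-1}=0\,.
$$
The matrix of multiplication by $x$ in this basis is the Jacobi matrix $J(\nu)$. It does not change when $\nu$ is multiplied by a constant. The matrices $J(\nu)$ of measures with infinite support form the convex set $\cJ$ of all Jacobi matrices on $\ell^2=\ell^2(\mathbb Z_+)$ of norm at most $1$ with $a_n>0$ for $n\ge1$.

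\vspace{.1in}
\noindent{\bf Definition.} The \emph{renormalization} $R:\cJ\to\cJ$ is given by $R\,J(\nu)=J(\cL_\f^*\nu)$. We also put $J_m(y)=J((\cL_\f^*)^m\delta_y)$ for $y\in I$.
\vspace{.1in}

Thus $J(\mu_\f)$ is a fixed point of $R$. The subject began with $\f=0$, when $\mu_\f$ is the balanced measure. Limit periodicity of $J(\mu_0)$ for certain polynomials was discovered in \cite{BBM}, \cite{BGH}, and Bellissard conjectured it for all expanding $T$; see \cite{BGVY}. In \cite{PVY2} it was proved for sufficiently hyperbolic $T$, by showing that the renormalization is a contraction. The balanced measure is special because of the identity $p_{dn}=\pm p_n\circ T$, which a general Gibbs measure does not satisfy. For the related self-similar measures on linear Cantor sets, almost periodicity was conjectured on numerical grounds in \cite{M}, \cite{KS}.

Now we introduce the two weights. Put
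$$
\tf=-\f-2\log|T'|,\qquad \Theta=P(\f)+P(\tf)\,.
$$
Fix two different points $y,y'\in I$, and let
\begin{equation}\label{uv}
u_m=(\cL_\f^*)^m\delta_y,\qquad v_m=(\cL_{\tf}^*)^m\delta_{y'}\,.
\end{equation}
These measures are not normalized, and their supports are disjoint. We write $H_vf(x)=\int(x-t)^{-1}f(t)\,dv(t)$. The idea of attaching a two weight Hilbert transform to $J_m(y)$, and of estimating it through the pressure, comes from \cite{BGVY}, \cite{VY}, \cite{PVY1}.

\begin{thm}[Main Theorem]\label{Main}
Let $T$ be an expanding polynomial and let $\f$ be a potential. The following are equivalent.
\begin{itemize}
\item[\rm(i)] $\sup_m\|H_{v_m}\|_{L^2(v_m)\to L^2(u_m)}<\infty$.
\item[\rm(ii)] $\Theta<0$.
\item[\rm(iii)] There are $C<\infty$ and $\theta<1$ such that
$$
\|R^mA-R^mA'\|\le C\theta^m\|A-A'\|,\qquad A,A'\in\cJ,\quad m\ge0\,.
$$
\item[\rm(iv)] There are $C<\infty$ and $\theta<1$ such that the coefficients of $J(\mu_\f)$, with $a_0=0$, satisfy
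$$
|a_{n+ld^m}-a_n|+|b_{n+ld^m}-b_n|\le C\theta^m,\qquad n,l,m\ge0\,.
$$
\end{itemize}
If these conditions hold, then for all $y_1,y_2\in I$
\begin{equation}\label{ncPFR}
\begin{gathered}
\|J_m(y_1)-J_m(y_2)\|\le C\theta^m|y_1-y_2|\,,\\
\|J(\mu_\f)-J_m(y_1)\oplus J_m(y_1)\oplus\cdots\|\le C\theta^m\,.
\end{gathered}
\end{equation}
If $\Theta=0$, then $\sum_ma_{d^m}=\infty$. If $\Theta>0$, then $a_{d^m}$ does not tend to $0$.
\end{thm}

\begin{cor}\label{geom}
For every expanding $T$ and every $t\in[0,2]$, statements {\rm(i)--(iv)} and \eqref{ncPFR} hold for $\f=-t\log|T'|$. In particular, the Hausdorff measure of dimension $\dim E$ on $E$ has a limit periodic Jacobi matrix.
\end{cor}

The endpoint $t=0$ is the case in Bellissard's conjecture.

\vspace{.1in}
\noindent{\bf Remarks.} 1. Let $\f=\log\pi_i$ on $I_i$, where $\pi_i>0$ and $\sum\pi_i=1$. Then $\mu_\f$ is a Bernoulli measure and $P(\f)=0$. We have $\Theta<0$ if $\sum_i\pi_i^{-1}\max_{I_i}|T'|^{-2}<1$, and $\Theta>0$ if $\pi_i<\min_{I_i}|T'|^{-2}$ for some $i$. Equal weights give $\Theta<0$ by the corollary. So by continuity all three signs of $\Theta$ occur for every $T$.

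2. If $\Delta$ is a component of $T^{-k}(I)$ and $k\le m$, then $u_m(\Delta)v_m(\Delta)|\Delta|^{-2}\asymp e^{(m-k)\Theta}$. So the Muckenhoupt condition on these intervals means $\Theta\le0$. At $\Theta=0$ it holds, and yet (i) fails.

3. Analyticity of $\f$ is essential for our proof, and we claim nothing for H\"older potentials. We also do not decide whether a weaker, asymptotic form of periodicity survives when $\Theta\ge0$.

\subsection{Inverse branches and components}

From now on $C,c>0$ and $\theta\in(0,1)$ denote constants depending only on $T$ and $\f$ (and on $y,y'$ where these occur). They may change from line to line. Further dependence is shown by a subscript. All Hilbert spaces are real.

Let $\ga_i:I\to I_i$ be the inverse branches of $T$. The critical values of $T$ are real and lie outside $I$. So for some $r>1$ the $\ga_i$ extend to univalent maps of $\C\setminus\{x\in\R:|x|\ge r\}$ into itself, real on $(-r,r)$ and with disjoint images. They strictly contract the hyperbolic metric of this domain. Let $\Om$ be a hyperbolic neighborhood of $I$, so small that the functions $\f\circ\ga_i$ are holomorphic near $\overline\Om$. Then $\ga_i(\overline\Om)\subset\Om$.

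For a word $w=w_1\dots w_m$ of length $|w|=m$ in the letters $1,\dots,d$, put
$$
\ga_w=\ga_{w_1}\circ\dots\circ\ga_{w_m},\qquad I_w=\ga_w(I),\qquad \f_w=\sum_{j<m}\f\circ T^j\circ\ga_w\,.
$$
Define $\tf_w$ in the same way, so that $e^{\tf_w}=(\ga_w')^2e^{-\f_w}$. By contraction and \eqref{PFR}, for $z,z'\in\Om$ we have
\begin{equation}\label{dist}
|\ga_w(z)-\ga_w(z')|\le C\theta^{|w|},\quad |\f_w(z)-\f_w(z')|\le C,\quad \sum_{|w|=m}|e^{\f_w(z)}|\asymp e^{mP(\f)},
\end{equation}
and likewise for $\tf$.

Let $\Delta_0$ be the closed interval between $I_1$ and $I_2$. Its interior is mapped outside $I$, so both of its ends are mapped to the same point $y_0\in\{-1,1\}$. Thus
\begin{equation}\label{fold}
\Delta_0=[\ga_1(y_0),\ga_2(y_0)],\qquad \ga_1'(y_0)\ga_2'(y_0)<0,\qquad \Delta_0\cap E=\emptyset\,.
\end{equation}
This is the \emph{fold}. We will also use Painlev\'e's theorem: since $E$ has zero length, a function holomorphic in $\Om\setminus E$ and bounded near $E$ is holomorphic in $\Om$.

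\vspace{.1in}
\noindent{\bf Definition.} Let $\mu=(\cL_\f^*)^m\nu$ and $D=d^m$. The \emph{components} of $q\in L^2(\mu)$ are the functions
$$
q_w=e^{\f_w/2}\,q\circ\ga_w\in L^2(\nu),\qquad |w|=m\,.
$$

The map $q\mapsto(q_w)$ is unitary, and we use it to identify
\begin{equation}\label{ident}
L^2(\mu)=\R^D\otimes L^2(\nu)\,.
\end{equation}
These identifications are consistent, that is, $(q_u)_v=q_{uv}$. The restriction of $q^2\mu$ to $I_w$ is the image of $q_w^2\nu$ under $\ga_w$.

\subsection{The interpolation matrix}

Let $\cP_n$ be the space of polynomials of degree less than $n$, and let $\Pi_n$ be the orthogonal projection onto it in the $L^2$ space under discussion. Define $\cE_m(z):\cP_D\to\C^D$ by $\cE_m(z)Q=(e^{\f_w(z)/2}Q(\ga_w(z)))_{|w|=m}$. Put
$$
U_m(z,z')=\cE_m(z)\cE_m(z')^{-1},\qquad U_m(z)=U_m(z,0),\qquad \Gamma_m(z)=\operatorname{diag}(\ga_w(z))\,.
$$
Note that $U_m(z)^{-1}=U_m(0,z)$. Lagrange interpolation at the zeros of $T^m-z'$ gives
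\begin{equation}\label{Lagr}
U_m(z,z')_{ww'}=(z-z')\,\frac{e^{\f_w(z)/2}\,\ga_{w'}'(z')\,e^{-\f_{w'}(z')/2}}{\ga_w(z)-\ga_{w'}(z')}\,.
\end{equation}
Since $\ga_{w'}'e^{-\f_{w'}/2}=\pm e^{\tf_{w'}/2}$, we obtain
\begin{equation}\label{UH}
\|U_m(y,y')\|=|y-y'|\,\|H_{v_m}\|_{L^2(v_m)\to L^2(u_m)}\,.
\end{equation}

Let $A=J(\nu)\in\cJ$. We identify $L^2(\nu)$ with $\ell^2$ by sending $p_s^\nu$ to the standard vector $e_s$. Let $f$ be a holomorphic matrix function in $\Om$, real on $I$, with $\|f\|\le1$. Multiplication by $f$ is the operator $f(A)=\frac1{2\pi i}\oint f(z)\otimes(z-A)^{-1}dz$. By the resolvent identity, whatever the size of $f$,
\begin{equation}\label{calc}
\|f(A)-f(A')\|\le C\|A-A'\|,\qquad \|[f(A),1\otimes\Pi_s]\|\le C\|[A,\Pi_s]\|=Ca_s(\nu)\,.
\end{equation}

Let $Q_0,\dots,Q_{D-1}$ be the orthonormal polynomials of $(\cL_\f^*)^m\delta_0$. The vectors
$$
\e_{Ds+j}=\pm\,\cE_m(0)Q_j\otimes e_s,\qquad 0\le j<D,\quad s\ge0,
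$$
form an orthonormal basis of $\R^D\otimes\ell^2$. Under \eqref{ident},
\begin{equation}\label{basis}
U_m(A)\e_{Ds+j}=\pm\,Q_j\cdot p_s^\nu\circ T^m\,.
\end{equation}
This is a polynomial of degree $Ds+j$. We choose the sign, which does not depend on $A$, to make its leading coefficient positive. Therefore \emph{the polynomials $p_n^\mu$ are obtained from the vectors $U_m(A)\e_n$ by the Gram--Schmidt process, and $R^mA$ is the matrix of $\Gamma_m(A)$ in the resulting basis}. In particular,
\begin{equation}\label{flag}
\cP_{Ds}=U_m(A)(\R^D\otimes\cP_s)\,.
\end{equation}

\section{Necessity in the Main Theorem}

In this section we prove that (i) implies (ii), and that (iii) implies (iv), which implies (ii). We also prove the last two claims of Theorem \ref{Main} and deduce Corollary \ref{geom} from the theorem.

\subsection{The two weight estimate implies $\Theta<0$}

Assume (i). The commutator of $H_{v_m}$ with multiplication by $x$ is the operator $f\mapsto\int f\,dv_m$. Its norm is $(u_m(I)v_m(I))^{1/2}\asymp e^{m\Theta/2}$, and hence $\Theta\le0$. Suppose that $\Theta=0$. Adding a constant to $\f$, we may assume $P(\f)=P(\tf)=0$. We shrink $\Om$ so that $\log\rho_\f$ and $\log\rho_{\tf}$ are holomorphic near its closure.

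\begin{lm}\label{homog}
Under these assumptions there is a function $G\not\equiv0$, holomorphic in $\Om\setminus E$ and real on $I\setminus E$, such that $\ga_i'e^{-\f_i}\,G\circ\ga_i=G$ for all $i$.
\end{lm}

\begin{proof}
Replace $\f$ by $\f+\log\rho_\f-\log\rho_\f\circ T$. This multiplies $u_m$ and $v_m$ by densities bounded above and below, so (i) is preserved. A solution $G$ for the new potential gives the solution $G/\rho_\f$ for the old one. So we may assume $\cL_\f1=1$.

Then the $u_m$ are probability measures. By \eqref{PFR}, $u_m\to\mu_\f$ and $v_m\to\rho_{\tf}(y')\mu_{\tf}$ weakly. Put $G_m(z)=\int(t-z)^{-1}du_m(t)$. Then
$$
\ga_i'e^{-\f_i}\,G_{m+1}\circ\ga_i=G_m+h_{i,m},\qquad h_{i,m}(z)=\int k_i(t,z)\,du_m(t),
$$
where
$$
k_i(t,z)=\ga_i'(z)e^{-\f_i(z)}\sum_j\frac{e^{\f_j(t)}}{\ga_j(t)-\ga_i(z)}-\frac1{t-z}\,.
$$
The poles at $t=z$ cancel, so $k_i$ is holomorphic in $\Om\times\Om$. Hence $h_{i,m}$ converges locally uniformly to a holomorphic function $h_i$.

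We have $\sum_i\ga_i'(z)(x-\ga_i(z))^{-1}=(T(x)-z)^{-1}$ and $\sum_ie^{\f_i}=1$. These give $\sum_ie^{\f_i(z)}k_i(t,z)=0$. Consequently
$$
\cL_{\tf}(G_{m+1}^2)=\sum_ie^{\f_i}(G_m+h_{i,m})^2=G_m^2+\sum_ie^{\f_i}h_{i,m}^2\,.
$$
Integrating against $v_m$, we get
$$
\int G_{m+1}^2\,dv_{m+1}-\int G_m^2\,dv_m=\sum_i\int e^{\f_i}h_{i,m}^2\,dv_m\,.
$$
Test the adjoint of $H_{v_m}$ on the function $1$. This shows that $\int G_m^2\,dv_m$ is bounded. So the limit of the right side is zero, and the $h_i$ vanish on the support $E$ of $\mu_{\tf}$. Thus $h_i\equiv0$, and $G=\lim G_m$ is the required function.
\end{proof}

By duality, (i) also holds with $\f,y$ and $\tf,y'$ interchanged. So the lemma gives a function $\widetilde G$ for $\tf$ as well. Since $e^{\f_i+\tf_i}=(\ga_i')^2$, the product $K=G\widetilde G$ satisfies $K\circ\ga_i=K$.

The forward orbit of any point of $T^{-1}\Om\setminus E$ meets $\overline{T^{-1}\Om}\setminus T^{-2}\Om$, which is a compact subset of $\Om\setminus E$. So $K$ is bounded near $E$, and hence holomorphic in $\Om$. The functional equation and \eqref{fold} give $G(\ga_1(y_0))G(\ga_2(y_0))\le0$. Thus $K$ has a zero $x_0\in\Delta_0$, and so it vanishes at all the points $\ga_w(x_0)$. Hence $K\equiv0$. This is impossible, because $\Om\setminus E$ is connected and $G,\widetilde G\not\equiv0$. We have proved that (i) implies (ii).

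\begin{proof}[Proof of Corollary \ref{geom}]
First let $\f=0$, and let $Q\in\cP_D$ be real. Write $Q^2=f_0+f_1T^m$ with $f_0,f_1\in\cP_D$. By Newton's identities the sums $\sum_wf_i(\ga_w(z))$ do not depend on $z$. So $\|\cE_m(z)Q\|^2$ is a nonnegative affine function of $z\in(-r,r)$. It follows that $\|U_m(y,y')\|^2\le(r+1)/(r-1)$. By \eqref{UH}, (i) holds, and hence $\Theta<0$.

For $\f=-t\log|T'|$ we have $\tf=-(2-t)\log|T'|$. So $\Theta$ is a convex function of $t$ with equal values at $0$ and $2$, and it is negative on $[0,2]$. Now apply Theorem \ref{Main}. For $t=\dim E\in(0,1)$, the measure $\mu_\f$ is the normalized Hausdorff measure \cite{PU}.
\end{proof}

\subsection{Contraction implies limit periodicity}

Assume (iii). Let $J=J(\mu_\f)$ and $A_\tau=(1-\tau)y_1+\tau J\in\cJ$, where $0<\tau\le1$. As $\tau\to0$, we have $U_m(A_\tau)\to U_m(y_1)\otimes1$ and $\Gamma_m(A_\tau)\to\Gamma_m(y_1)\otimes1$ in norm. The Gram--Schmidt process is continuous, so
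$$
R^mA_\tau\to J_m(y_1)\oplus J_m(y_1)\oplus\cdots\quad\text{entrywise}.
$$
The norm is lower semicontinuous under entrywise convergence, and $R^mJ=J$. So (iii) gives both inequalities in \eqref{ncPFR}. The second of them contains (iv).

\subsection{Limit periodicity implies $\Theta<0$}

\begin{lm}\label{bond}
Let $\mu=(\cL_\f^*)^k\nu$, $n\ge1$ and $N=d^kn$. Define $q,\widetilde q\in L^2(\mu)$ by their components:
$$
q_w=e^{\f_w/2}p_n^\nu,\qquad \widetilde q_w=\ga_w'e^{-\f_w/2}p_{n-1}^\nu,\qquad |w|=k\,.
$$
Then $q\in\cP_{N+1}$, $\widetilde q\perp\cP_{N-1}$, $\|q\|\|\widetilde q\|\asymp e^{k\Theta/2}$, and
$$
a_N(\mu)=a_n(\nu)\,(q,p_N^\mu)\,(\widetilde q,p_{N-1}^\mu)\,.
$$
\end{lm}

\begin{proof}
The norms are given by \eqref{dist}. Let $\lambda$ be the leading coefficient of $T^k$, and let $\kappa_i$ be that of $p_i$. Since $q=p_n^\nu\circ T^k$, we have $(q,p_N^\mu)=\lambda^n\kappa_n^\nu/\kappa_N^\mu$.

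For a polynomial $f$,
$$
(f,\widetilde q)=\int p_{n-1}^\nu(z)\sum_{T^k(x)=z}\frac{f(x)}{(T^k)'(x)}\,d\nu(z)\,.
$$
If $f=x^j(T^k(x))^i$ with $j<d^k$, the inner sum is $z^i/\lambda$ for $j=d^k-1$, and it is $0$ otherwise. So $\widetilde q\perp\cP_{N-1}$ and $(\widetilde q,p_{N-1}^\mu)=\lambda^{-n}\kappa_{N-1}^\mu/\kappa_{n-1}^\nu$. It remains to use $a_i=\kappa_{i-1}/\kappa_i$.
\end{proof}

Normalize $P(\f)=0$ and take $\nu=\mu=\mu_\f$, $J=J(\mu_\f)$. By \eqref{flag}, the operator $U_1(J)(1\otimes\Pi_n)U_1(J)^{-1}$ is a projection onto $\cP_{dn}$. By \eqref{calc} it differs from $1\otimes\Pi_n$ by at most $Ca_n$. The distance between two orthogonal projections does not exceed the distance between any two projections with the same ranges. Hence $\|\Pi_{dn}-1\otimes\Pi_n\|\le Ca_n$.

Take $n=d^m$ and $N=d^{m+k}$, $k\ge1$, and iterate this estimate:
$$
\|\Pi_N-1\otimes\Pi_n\|\le C\delta,\qquad \delta=\sum_{j=m}^{m+k-1}a_{d^j}\,.
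$$
Apply \eqref{calc} and \eqref{dist} to each component of the functions in Lemma \ref{bond}. We get $\|(1\otimes\Pi_n)q\|\le Ca_n\|q\|$ and $\|\widetilde q-(1\otimes\Pi_n)\widetilde q\|\le Ca_n\|\widetilde q\|$. So if $\delta$ is smaller than a constant $\delta_0>0$, then
$$
|(q,p_N)|=\|q-\Pi_Nq\|\ge\tfrac12\|q\|,\qquad |(\widetilde q,p_{N-1})|=\|\Pi_N\widetilde q\|\ge\tfrac12\|\widetilde q\|\,.
$$
The lemma now gives
\begin{equation}\label{lower}
a_{d^{m+k}}\ge c\,e^{k\Theta/2}a_{d^m}\qquad\text{whenever}\quad\sum_{j=m}^{m+k-1}a_{d^j}<\delta_0\,.
\end{equation}

Suppose that $\sum a_{d^m}<\infty$. Fix a large $m$ in \eqref{lower} and let $k\to\infty$. We get $\Theta<0$. In particular, (iv) implies (ii).

Suppose that $\Theta>0$ and $a_{d^m}\to0$. Fix $k$ with $ce^{k\Theta/2}>1$. Then \eqref{lower} gives $a_{d^{m+k}}>a_{d^m}>0$ for all large $m$, which is absurd. This proves the last two claims of Theorem \ref{Main}.

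\section{The two weight estimate. The beginning of the proof of sufficiency}

In the rest of the paper $\Theta<0$. We have to prove (i) and (iii). The first comes together with an extra piece of information: $U_m$ acts essentially on the last few letters of a word.

\begin{lm}\label{twoweight}
For $z,z'\in\Om$ and $0\le j\le m$,
$$
\|U_m(z,z')\|\le C,\qquad \|U_m(z,z')-1_{d^{m-j}}\otimes U_j(z,z')\|\le C\theta^j\,.
$$
In particular, {\rm(i)} holds.
\end{lm}

\begin{proof}
Let $w=iv$ and $w'=i'v'$, where $i,i'$ are letters. By \eqref{Lagr}, the $(w,w')$ entry of $U_m-1_d\otimes U_{m-1}$ equals
$$
\pm(z-z')\,e^{\f_v(z)/2}e^{\tf_{v'}(z')/2}\,k_{ii'}(\ga_v(z),\ga_{v'}(z')),
$$
where
$$
k_{ii'}(x,x')=\frac{e^{\f_i(x)/2}\ga_{i'}'(x')e^{-\f_{i'}(x')/2}}{\ga_i(x)-\ga_{i'}(x')}-\frac{\delta_{ii'}}{x-x'}\,.
$$
These kernels are bounded on $\Om\times\Om$. Indeed, for $i\ne i'$ the denominator stays away from zero, and for $i=i'$ the poles cancel. By \eqref{dist}, the Hilbert--Schmidt norm of $U_m-1_d\otimes U_{m-1}$ is at most $Ce^{m\Theta/2}$. Since $U_0=1$, both estimates follow by summation. Then \eqref{UH} gives (i).
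\end{proof}

\noindent{\bf Definition.} The \emph{block} of order $k$ and number $s$ in $L^2(\mu)$ is the span of the polynomials $p_n^\mu$ with $d^ks\le n<d^k(s+1)$. The orthogonal projection onto a block $V$ is denoted by $\Pi_V$.
\vspace{.1in}

Blocks are nested like $d$-adic intervals. The next lemma says that large blocks hardly interact, while the polynomials inside one block are tied together.

\begin{lm}\label{blocks}
Let $\mu=(\cL_\f^*)^j\nu$, where $\nu$ is any measure on $I$ with infinite support.
\begin{itemize}
\item[\rm(a)] If $d^j$ divides $n$, then $a_n(\mu)\le C\theta^j$. Otherwise $a_n(\mu)\ge c_j$.
\item[\rm(b)] If $V$ is a block of order $j$, $k\le j$, and $X$ is a $d^k\times d^k$ matrix, then $\|[X\otimes1,\Pi_V]\|\le C\theta^{j-k}\|X\|$.
\item[\rm(c)] For every word $w$ there are $j(w)$ and $c_w>0$ such that, if $j\ge j(w)$, then
$$
\int_{I_w}(p_n^2+a_n^2p_{n-1}^2)\,d\mu\ge c_w\qquad\text{for all }n\,.
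$$
\end{itemize}
\end{lm}

\begin{proof}
Put $U=U_j(J(\nu))$. By Lemma \ref{twoweight},
\begin{equation}\label{almost}
\|U^{\pm1}\|\le C,\qquad \|[X\otimes1,U^{\pm1}]\|\le C\theta^{j-k}\|X\|\,.
\end{equation}

(a) The upper bound follows from Lemma \ref{bond}. By \eqref{almost}, $\dist(U\e_n,\cP_n)\asymp1$. So the leading coefficient of $p_n^\mu$ is comparable to that of the polynomial \eqref{basis}. If $n=d^js+i$ with $0<i<d^j$, this shows that $a_n(\mu)$ is comparable to the entry $a_i>0$ of the fixed matrix $J_j(0)$.

(b) Let $n=d^js$. By \eqref{flag}, $\Pi'=U(1\otimes\Pi_s)U^{-1}$ is a projection onto $\cP_n$. Hence
$$
\|(1-\Pi_n)(X\otimes1)\Pi_n\|=\|(1-\Pi_n)[X\otimes1,\Pi']\Pi_n\|\le C\theta^{j-k}\|X\|\,.
$$
The same holds for $X^T$, and this bounds $[X\otimes1,\Pi_n]$. Finally, $\Pi_V$ is a difference of two such projections $\Pi_n$.

(c) It is enough to find one suitable $j$, since the class of measures $\mu$ decreases as $j$ grows. Let $k=|w|$. Multiplication by the characteristic function $\chi$ of $I_w$ is an operator of the form $X\otimes1$.

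Let $V$ be the block of order $j$ containing $p_n$, and let $s$ be its number. Let $\xi\in\R^{d^j}$ be the coordinate vector of a word beginning with $w$, and put $q=\Pi_VU(\xi\otimes e_s)$. By \eqref{flag} and \eqref{almost},
$$
\|q\|=\dist(U(\xi\otimes e_s),\cP_{d^js})\ge c\,.
$$
By \eqref{almost} and (b), $\|\chi q-q\|\le C\theta^{j-k}$. Fix $j$ so large that this forces $\|\chi q\|\ge\frac12\|q\|$. Then $\|\chi p_i\|^2\ge d^{-j}/4$ for some $p_i\in V$.

Now run the three term recurrence from $n$ to $i$. We divide only by coefficients that lie inside the block, so (a) gives $p_i^2\le C_j(p_n^2+a_n^2p_{n-1}^2)$ on $I$. This proves (c).
\end{proof}

\section{Reduction of the contraction estimate to mixing on blocks}

For a self-adjoint operator $S$ and a subspace $V$, let $\osc(S,V)$ be the length of the interval $\{(Sq,q):q\in V,\ \|q\|=1\}$. The following theorem is the heart of the paper. It says that an operator which ignores the first $m$ letters is almost scalar on blocks of much smaller order.

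\begin{thm}\label{mixing}
Let $\mu=(\cL_\f^*)^m\nu$, where $\nu$ is any measure on $I$ with infinite support. Let $S$ be a bounded self-adjoint operator on $L^2(\mu)$ of the form $1_{d^m}\otimes S'$. Then for every block $V$ of order $k\le m$,
$$
\osc(S,V)\le C\theta^{m-k}\|S\|\,.
$$
\end{thm}

Its proof occupies the next three sections. Here we deduce (iii) from it. The computation is the differentiation of a $QR$ factorization, familiar from the theory of Toda flows \cite{DLT}.

Let $A_t=(1-t)A+tA'$ and $\eta=\|A-A'\|$. A dot will denote the derivative in $t$. On the fixed space $\R^D\otimes\ell^2$ consider
$$
U=U_m(A_t),\qquad \Gamma=\Gamma_m(A_t),\qquad Y=\dot UU^{-1}\,.
$$
Let $m'=\lfloor m/2\rfloor$. By Lemma \ref{twoweight} and \eqref{calc}, there is an operator $Y'$ with
$$
\|Y-1_{d^{m'}}\otimes Y'\|\le C\theta^m\eta,\qquad \|Y'\|\le C\eta\,.
$$
By \eqref{dist} and \eqref{calc}, we have $\|\dot\Gamma\|\le C\theta^m\eta$ and $\|\Gamma-\Gamma_{m'}(0)\otimes1\|\le C\theta^m$. Hence
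\begin{equation}\label{small}
\|\dot\Gamma+[\Gamma,Y]\|\le C\theta^m\eta\,.
\end{equation}

Let $O$ be the orthogonal operator that takes $\e_n$ to the $n$-th orthonormal polynomial $p_n$. We write all matrices in the basis $\e_n$. Then $U=OZ$, where $Z$ is upper triangular with positive diagonal. The entries of $Z$ and $Z^{-1}$ are smooth in $t$. The matrix $J=R^mA_t$ is
$$
J=O^T\Gamma O=Z\Lambda Z^{-1},\qquad \Lambda=U^{-1}\Gamma U\,.
$$
Multiplication by $x$ raises the degree by one, so $\Lambda_{ij}=0$ for $i>j+1$. Thus the entries of $Z\Lambda Z^{-1}$, and also those of $Z^TZ=U^TU$, are finite sums, and we may differentiate them. With the upper triangular matrix $B=\dot ZZ^{-1}$, we obtain entrywise
$$
\dot J=O^T(\dot\Gamma+[\Gamma,Y])O+BJ-JB,\qquad B+B^T=O^T(Y+Y^T)O\,.
$$

Put $S=1_{d^{m'}}\otimes(Y'+Y'^T)$ and $S_{ij}=(Sp_j,p_i)$. Look at the entries $(n,n-1)$ and $(n,n)$. By \eqref{small}, up to errors not exceeding $C\theta^m\eta$,
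$$
\dot a_n=\tfrac12a_n(S_{nn}-S_{n-1,n-1}),\qquad \dot b_n=a_{n+1}S_{n,n+1}-a_nS_{n-1,n}\,.
$$

Let $k=\lfloor m/4\rfloor$. If $d^k$ divides $n$, then $a_n\le C\theta^k$ by Lemma \ref{blocks}(a). Otherwise $p_{n-1}$ and $p_n$ lie in one block $V$ of order $k$. Then Theorem \ref{mixing}, with $m'$ in place of $m$, gives
$$
|S_{nn}-S_{n-1,n-1}|+|S_{n-1,n}|\le2\osc(S,V)\le C\theta^{m'-k}\eta\,.
$$
In both cases $a_n(|S_{nn}-S_{n-1,n-1}|+|S_{n-1,n}|)\le C\theta^m\eta$, with a new $\theta$. Since $\dot J$ is tridiagonal, integration in $t$ gives (iii).

\section{Analytic coordinates for the components of a block}

For a measure $\nu$ and an index $s$ we write
$$
\vec p_s=(p_s^\nu,\ a_s(\nu)p_{s-1}^\nu)^T\,.
$$
For a holomorphic function $\al:\Om\to\C^2$, let $\|\al\|_\Om$ be its $L^2$ norm with respect to area. The point of the next lemma is that its constant depends on neither the order nor the number of the block.

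\begin{lm}\label{regular}
Let $\mu=(\cL_\f^*)^k\nu$, and let $q$ belong to the block of order $k$ and number $s$. Then there are holomorphic functions $\al_w:\Om\to\C^2$, real on $I$, such that
$$
q_w=\al_w^T\vec p_s\quad(|w|=k),\qquad \sum_{|w|=k}\|\al_w\|_\Om^2\le C\|q\|^2\,.
$$
\end{lm}

\begin{proof}
Write $U=U_k(z)$, and view $q$ as the vector function $(q_w)$. By \eqref{flag}, $q=UQ$, where $Q$ is a vector polynomial of degree at most $s$. Also $q\perp U(\R^{d^k}\otimes\cP_s)$. This means that $f=U^Tq$ satisfies $\Pi_sf=0$, where $\Pi_s$ acts on each coordinate.

Put $K=U^{-1}(U^T)^{-1}$, so that $Q=Kf$. Then
$$
Q=p_s\int Qp_s\,d\nu+\Pi_sQ=p_s\int Qp_s\,d\nu+(\Pi_sK-K\Pi_s)f\,.
$$
By the Christoffel--Darboux formula, the value of the last term at $z$ is
$$
a_s\int\frac{K(t)-K(z)}{z-t}\,\bigl(p_s(z)p_{s-1}(t)-p_{s-1}(z)p_s(t)\bigr)f(t)\,d\nu(t)\,.
$$
By Lemma \ref{twoweight}, $\|K\|\le C$ in $\Om$. So the divided difference is holomorphic in $z\in\Om$ and has norm at most $C$ for $t\in I$. Moreover $a_s\le1$ and $\|Q\|+\|f\|\le C\|q\|$.

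Hence $Q=Q'p_s+Q''a_sp_{s-1}$, where the vector functions $Q',Q''$ are holomorphic in $\Om$, real on $I$, and bounded in Euclidean norm by $C\|q\|$. Take $\al_w=((UQ')_w,(UQ'')_w)^T$.
\end{proof}

We also need a classical identity. For a $2\times2$ matrix measure $\Sigma$ on $I$, put
$$
M_\Sigma(z)=\int\frac{d\Sigma(t)}{t-z}-\frac12\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
If $\Sigma=\vec p_s\vec p_s^{\,T}\nu$, then
\begin{equation}\label{det}
\det M_\Sigma\equiv-\tfrac14\,.
\end{equation}
For $s=0$ this is obvious. For $s\ge1$ put $r_j(z)=\int(t-z)^{-1}p_j\,d\nu$. Then $\int(t-z)^{-1}p_ip_j\,d\nu=p_i(z)r_j(z)$ for $i\le j$. The Christoffel--Darboux formula gives $a_s(p_{s-1}r_s-p_sr_{s-1})=1$. So with $\zeta=a_sp_{s-1}r_s$, the determinant equals $\zeta(\zeta-1)-(\zeta-\frac12)^2=-\frac14$.

\section{Failure of mixing produces two orthogonal families}

Suppose that Theorem \ref{mixing} is false. Then for every $N\ge3$ it fails with the constants $N$ and $\theta_N=1-1/N$ in place of $C$ and $\theta$. We take a counterexample for each $N$. All the objects below depend on $N$, and the limits are taken as $N\to\infty$.

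\subsection{The choice of a scale}

Pick an orthonormal polynomial in the offending block. For $k\le m$ let $V_k$ be the block of order $k$ containing it, and for $k>m$ put $V_k=L^2(\mu)$. Choose $k\ge0$ to maximize $\theta_N^k\osc(S,V_k)$. For this $k$ we still have $\osc(S,V_k)>N\theta_N^{m-k}\|S\|$. Since $\osc(S,V_k)\le2\|S\|$, it follows that $m-k\to\infty$. By maximality,
$$
\osc(S,V_{k+j})\le\theta_N^{-j}\osc(S,V_k),\qquad j\ge0\,.
$$

Multiply $S$ by a positive number and add a multiple of the identity, so that its numerical range on $V_k$ becomes $[-1,1]$. Choose unit vectors $q^\pm\in V_k$ with $(Sq^\pm,q^\pm)=\pm1$.

Let $\Pi^j$ be the orthogonal projection onto $V_{k+j}$. The numerical range of $S$ on $V_{k+j}$ contains $[-1,1]$ and has length at most $2\theta_N^{-j}$. So $\|\Pi^jS\Pi^j\|\le2\theta_N^{-j}-1$. For $f^\pm=(S\mp1)q^\pm$ this gives
\begin{equation}\label{defect}
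\|\Pi^jf^\pm\|^2=\|\Pi^jSq^\pm\|^2-1\le(2\theta_N^{-j}-1)^2-1=:\delta_{N,j}^2\,.
\end{equation}

\begin{lm}\label{orth}
For every fixed $l\ge0$,
$$
\sum_{|w|=|w'|=k+l}(q_w^+,q_{w'}^-)^2\to0\,.
$$
\end{lm}

\begin{proof}
Let $N$ be so large that $k+l\le m$. Let $X$ be a $d^{k+l}\times d^{k+l}$ matrix with $\|X\|\le1$, and write $X$ also for $X\otimes1$. This operator commutes with $S$, so
\begin{equation}\label{comm}
2(Xq^+,q^-)=(Xq^+,f^-)-(f^+,X^Tq^-)\,.
\end{equation}

We have $\|(1-\Pi^j)Xq^+\|\le C_l\theta^j$ for all $j\ge0$. This is trivial for $j<l$ and for $j>m-k$, and otherwise it follows from Lemma \ref{blocks}(b). Expand $Xq^+$ by the projections $\Pi^j-\Pi^{j-1}$, with $\Pi^{-1}=0$, and use \eqref{defect}:
$$
|(Xq^+,f^-)|\le C_l\sum_{j\ge0}\theta^j\delta_{N,j}\,.
$$
Here $\theta<1$ is fixed and $\theta_N\to1$. So the sum tends to $0$ by dominated convergence. The other term in \eqref{comm} is treated in the same way.

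Thus $(Xq^+,q^-)\to0$ uniformly in $X$. This says that the trace norm of the matrix $((q_w^+,q_{w'}^-))_{w,w'}$ tends to $0$. Hence so does its Hilbert--Schmidt norm.
\end{proof}

\subsection{The choice of two components}

Put $\nu_l=(\cL_\f^*)^{m-k-l}\nu$ for $0\le l\le m-k$. Choose two words $u^+,u^-$ of length $k$ independently at random, with probabilities $\|q_{u^+}^+\|^2$ and $\|q_{u^-}^-\|^2$. Set
$$
g^\pm=q_{u^\pm}^\pm/\|q_{u^\pm}^\pm\|\in L^2(\nu_0)\,.
$$

Both $q^+$ and $q^-$ lie in $V_{k+l}$. Let $s_l$ be the number of this block, and let $\vec p_{s_l}$ be formed with the measure $\nu_l$. By Lemma \ref{regular},
$$
g_v^\pm=(\al_v^\pm)^T\vec p_{s_l}\quad(|v|=l),\qquad \mathbb E\sum_{|v|=l}\|\al_v^\pm\|_\Om^2\le C\,.
$$
The expectation of $\sum_{|v|=|v'|=l}(g_v^+,g_{v'}^-)^2$ is the sum in Lemma \ref{orth}, which is at most $1$ and tends to $0$. Consider the random variables
$$
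\sum_{l\le m-k}2^{-l}\sum_{|v|=l}\bigl(\|\al_v^+\|_\Om^2+\|\al_v^-\|_\Om^2\bigr),\qquad \sum_{l\le m-k}2^{-l}\sum_{|v|=|v'|=l}(g_v^+,g_{v'}^-)^2\,.
$$
The expectation of the first is bounded, and that of the second tends to $0$. By Chebyshev's inequality we can fix $u^\pm$ so that each variable is at most three times its expectation.

\subsection{Passing to the limit}

By a diagonal argument we pass to a subsequence along which the following hold. Each $\al_v^\pm$ converges locally uniformly in $\Om$; we denote the limit by the same symbol. Each matrix measure $\vec p_{s_l}\vec p_{s_l}^{\,T}\nu_l$ converges weakly to a positive semidefinite measure $\Sigma_l$. For $|v|=l$ put $\sigma_v^\pm=(\al_v^\pm)^T\Sigma_l\al_v^\pm$. We omit the subscript for the empty word. The limit objects have three properties.

\begin{itemize}
\item[(A)] The support of $\Sigma_l$ is $E$, and $\det M_{\Sigma_l}\equiv-\frac14$.
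\item[(B)] The $\sigma^\pm$ are probability measures, and the restriction of $\sigma^\pm$ to $I_v$ is the image of $\sigma_v^\pm$ under $\ga_v$.
\item[(C)] If $|v|=|v'|=l$, then the measure $(\al_v^+)^T\Sigma_l\al_{v'}^-$ is zero.
\end{itemize}

Indeed, $\nu_l$ is carried by $T^{-(m-k-l)}(I)$ and $m-k\to\infty$. So $\Sigma_l$ is carried by $E$, and by Lemma \ref{blocks}(c) it charges every $I_w$. Together with \eqref{det} this gives (A). Property (B) holds because $\sigma_v^\pm$ is the weak limit of $(g_v^\pm)^2\nu_l$.

The measure in (C) is the weak limit of $g_v^+g_{v'}^-\nu_l$. The intervals $I_w$ with $|w|$ fixed are separated from each other, and for large $N$ they carry $\nu_l$. So the limit gives $I_w$ the mass $\lim(g_{vw}^+,g_{v'w}^-)=0$, for every $w$. This proves (C).

\section{The fold destroys the splitting}

\begin{lm}\label{rigid}
There are no positive semidefinite matrix measures $\Sigma_l$, $l\ge0$, and holomorphic functions $\al_v^\pm:\Om\to\C^2$, real on $I$, with the properties {\rm(A), (B), (C)}.
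\end{lm}

\begin{proof}
Suppose that they exist. For holomorphic $\al,\beta:\Om\to\C^2$ put $\{\al,\beta\}=\al^TM_{\Sigma_l}\beta$. The index $l$ will always be the length of the words involved. This function is holomorphic in the connected set $\Om\setminus E$. It differs from the Cauchy transform of the measure $\al^T\Sigma_l\beta$ by a function holomorphic in all of $\Om$. So it continues holomorphically across a point of $E$ exactly when that measure vanishes near the point. By (A),
\begin{equation}\label{Gram}
\{\al,\al\}\{\beta,\beta\}=\{\al,\beta\}^2-\tfrac14\det(\al,\beta)^2\,.
\end{equation}
Put $F_v^\pm=\{\al_v^\pm,\al_v^\pm\}$. By (C) and \eqref{Gram},
\begin{equation}\label{product}
\{\al_v^+,\al_{v'}^-\}\ \text{ and }\ F_v^+F_{v'}^-\ \text{ are holomorphic in }\Om\qquad(|v|=|v'|)\,.
\end{equation}

\vspace{.1in}
\noindent{\bf Step 1. No $F_v^\pm$ continues meromorphically across a point of $E$.}

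Let $\al$ be real on $I$, and suppose that $\{\al,\al\}\not\equiv0$ is meromorphic near a point of $E$. Since $E$ is perfect, we may assume that it is holomorphic there. Then $\al^T\Sigma_l\al$ vanishes near this point. By positivity of $\Sigma_l$, so does $\al^T\Sigma_l\beta$ for every constant vector $\beta$. By \eqref{Gram}, $\{\beta,\beta\}$ is meromorphic near the point for every such $\beta$. This contradicts the fact that the support of $\Sigma_l$ is $E$.

So it is enough to check that all the measures $\sigma_v^\pm$ are nonzero, for then $F_v^\pm\not\equiv0$. For the empty word this is part of (B). By what we have just proved, $\sigma^\pm$ then has support $E$. Hence $\sigma_v^\pm\ne0$ for all $v$, again by (B).

\vspace{.1in}
\noindent{\bf Step 2. If $|v|=|v'|$, then $F_v^+F_{v'}^+\ge0$ on $I\setminus E$.}

Suppose that $\det(\al_v^+,\al_{v'}^+)\not\equiv0$. Then $\al_v^-$ is a combination of $\al_v^+$ and $\al_{v'}^+$ with meromorphic coefficients. By \eqref{product}, $F_v^-$ is meromorphic in $\Om$, contrary to Step 1. So the determinant vanishes, and \eqref{Gram} gives $F_v^+F_{v'}^+=\{\al_v^+,\al_{v'}^+\}^2$. This is the square of a function that is real on $I\setminus E$.

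\vspace{.1in}
\noindent{\bf Step 3. We have $F_v^+=\ga_v'\,F^+\circ\ga_v$.}

The kernel $\ga_v'(z)(\ga_v(t)-\ga_v(z))^{-1}-(t-z)^{-1}$ is holomorphic in $\Om\times\Om$, and $\ga_v(\Om)\cap E=\ga_v(E)$. So (B) implies
$$
\ga_v'\,F^\pm\circ\ga_v=F_v^\pm+h^\pm,
$$
where $h^\pm$ are holomorphic in $\Om$. Multiply these two equalities and use \eqref{product}. We find that the sum of the functions $h^+F_v^-$ and $h^-F_v^+$ is holomorphic in $\Om$. Their product is holomorphic too, by \eqref{product}.

Hence both functions are bounded near $E$, and by Painlev\'e's theorem both are holomorphic in $\Om$. If $h^+\not\equiv0$, then $F_v^-$ is meromorphic, contrary to Step 1. So $h^+\equiv0$.

\vspace{.1in}
\noindent{\bf Step 4. Counting zeros.}

Let $u$ be any word, and let $y_0\in I\setminus E$ be the point from \eqref{fold}. By Steps 2 and 3,
$$
\ga_{u1}'(y_0)\,\ga_{u2}'(y_0)\,F^+(\ga_{u1}(y_0))\,F^+(\ga_{u2}(y_0))\ge0\,.
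$$
The derivative $\ga_u'$ has constant sign on $I$. So $\ga_{u1}'(y_0)\ga_{u2}'(y_0)<0$ by \eqref{fold}. Thus the values of $F^+$ at the two ends of $\ga_u(\Delta_0)$ have a nonpositive product. This interval does not meet $E$, so $F^+$ has a zero in it, and so does $F^+F^-$.

The intervals $\ga_u(\Delta_0)\subset I$ are pairwise disjoint. Hence $F^+F^-$ has infinitely many zeros in $I$, and by \eqref{product} it vanishes identically. But $\Om\setminus E$ is connected, and by Step 1 neither factor vanishes identically. This contradiction proves the lemma.
\end{proof}

The preceding section constructed such objects under the assumption that Theorem \ref{mixing} is false. So Theorem \ref{mixing} holds, and with it (iii). This finishes the proof of Theorem \ref{Main}.

\end{document}
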